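\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\A}{\mathscr A}\newcommand{\C}{\mathscr C}\newcommand{\D}{\mathscr D}
\newcommand{\Hk}{\mathscr H}\newcommand{\J}{\mathscr J}\newcommand{\M}{\mathscr M}
\newcommand{\Pu}{\mathscr P}\newcommand{\T}{\mathscr T}\newcommand{\Z}{\mathscr Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\ff}{\mathfrak f}
\newcommand{\un}{\mathbf 1}\newcommand{\bt}{\mathbf t}\newcommand{\tS}{\widetilde S}
\newcommand{\pH}{{}^pH}\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Irr}{Irr}
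\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\id}{id}\DeclareMathOperator{\ind}{ind}

\title{On crossed S-matrices and the characters of algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be an arbitrary affine algebraic group over $\overline{\mathbb F}_p$, possibly disconnected. We attach to $G$ a collection of modular categories whose simple objects index character sheaves on $G$. For every Frobenius map $F$, we parametrize the irreducible characters of $G^F$ and of its pure inner forms by the simple objects of invertible module categories over these. We prove that the matrix relating characters to character sheaves is the direct sum of the corresponding crossed S-matrices. This was predicted by Deshpande, who proved it when the identity component of $G$ is solvable. We also show that his multiplicity formula for multifusion categories holds for the geometric, untruncated, induction functor.
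\end{abstract}

\section{Introduction}
The aim of this paper is to find the analogue of Lusztig's nonabelian Fourier transform for an arbitrary affine algebraic group over a finite field. Let us first recall the case of a connected reductive group $G$ with a Frobenius map $F$. The character sheaves on $G$ and the irreducible representations of $G^F$ are both obtained by applying induction functors to the Hecke category, and both fall into finite families. To each family Lusztig attached a Fourier matrix, which governs the multiplicities under induction \cite{L1,L2}. He conjectured that it also relates the two bases of class functions. Shoji \cite{Sh} proved this for groups with connected center, under a mild condition on $p$. Later the unipotent families were identified with centers of multifusion categories \cite{BFO,L5,L6}.

In \cite{D5}, Deshpande studied the semisimple model of this situation, namely induction from an invertible bimodule category over a multifusion category to its center. He expressed the multiplicities in terms of the crossed S-matrix introduced in \cite{D3}. In \cite[\S1.1]{D3} he predicted that crossed S-matrices relate characters and character sheaves on every algebraic group. For unipotent groups this follows from the theory of Boyarchenko and Drinfeld \cite{Bo,BD} and his own work (see \cite{D2}). In \cite{D4} he extended it to groups with solvable identity component. For groups which are neither reductive nor solvable, the results known to us concern generic character sheaves on quotients of parahoric groups \cite{L3,BC,Y}.

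We prove the prediction for all affine algebraic groups, with no condition on $p$ or on the finite field (Theorem \ref{t:main}). Thus it holds, for instance, for parabolic subgroups, for disconnected reductive groups and for the groups $\mathrm{GL}_n(\mathbb F_q[t]/t^r)$. Lusztig observed in \cite[\S13]{L3} that simple perverse sheaves cannot suffice in this generality. As in \cite{D4}, our character sheaves are induced from simple perverse sheaves on subgroups.

The method of \cite{Bo,BD} reduces the problem to a group whose unipotent radical is of Heisenberg type. For such a group we construct a Hecke category. The underlying homogeneous space is not proper, but integration along the noncompact directions is always a Fourier--Deligne transform, so purity survives. We then compute the twisted cocenter of the trace of this category in two ways, corresponding to the two ways of cutting a torus. One way gives character sheaves, the other gives irreducible characters, and the change of basis can be computed in a fusion category.

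The idea that Lusztig's Fourier transform should arise by interchanging two traces is due to Ben-Zvi and Nadler \cite{BN}. For reductive groups, traces of Hecke categories are studied in \cite{E,GRV,R}, and Reeves \cite{R} poses the problem of deriving Lusztig's character formula from them. Our multifusion categories are modelled on those of Lusztig \cite{L4}, and the use of hard Lefschetz to prove their rigidity comes from Elias and Williamson \cite{EW}.

\section{Preliminaries and main results}
We work over $\overline{\mathbb F}_p$ and pass to perfectizations, so that Frobenius maps are automorphisms. Sheaves have coefficients in $\overline{\mathbb Q}_\ell$, which we identify with $\CC$. We often describe a complex by a formula for its stalks, in which $\int$ denotes cohomology with compact support. The set of simple objects of a semisimple category $\A$ is denoted by $\cO_\A$.

\subsection{Sheaves, functions and Shintani descent}\label{s:fun}
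We use the setting of \cite{D2}. Let $F$ be a Frobenius map of an affine algebraic group $G$. Put $\widetilde G=G\rtimes\langle\tau\rangle$, where $\tau^{-1}g\tau=F(g)$, and $G_n=G\tau^n$. We call $n$ the \emph{level}. Let $\D_n=\D_G(G_n)$ be the conjugation equivariant derived category, and write $FK$ for $F^*K$. The sum of the $\D_n$ is monoidal under convolution with compact support.

For $n>0$, Lang's theorem identifies $\D_n$ with $\bigoplus_sD^b(\mathrm{Rep}\,G^s)$. Here $s$ runs over the finitely many $G$-orbits in $G_n$, and the centralizers $G^s$ are the pure inner forms of $G^{F^n}$. For a simple object $R\in\D_1$, viewed as a local system, put $\ch_R(\sigma,g)=\tr(g^{-1},R_\sigma)$. These functions form the set $\Irr(G,F)$ of irreducible characters of all the pure inner forms of $G^F$.

Let $\Fun_{r,n}$ be the space of $G$-invariant functions on commuting pairs $(\sigma,s)\in G_r\times G_n$. If $K\in\D_n$, a morphism $\varphi:F^rK\to K$ makes $\sigma$ act on $K_s$, and the trace is a function $t_{K,\varphi}\in\Fun_{r,n}$. The \emph{twist} $\vartheta_K:F^nK\to K$ is the canonical isomorphism for which $s$ acts trivially on $K_s$. For $r>0$ we convolve functions in the variable $s$, and the trace formula gives
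\begin{equation}\label{e:GL}
t_{K*K',\varphi*\varphi'}=t_{K,\varphi}*t_{K',\varphi'}.
\end{equation}
By linearity this does not require $\varphi,\varphi'$ to be invertible. We identify each $\Fun_{1,n}$ with $\Fun:=\Fun_{1,0}$ by writing $s=g\sigma^n$. This respects convolution.

For $r,n>0$ the commuting pairs form a finite groupoid, and $\Fun_{r,n}$ has two orthogonal bases, defined up to scalars. The first consists of the twisted irreducible characters of the groups $G^s$. These are the trace functions of the $F^r$-stable simple objects of $\D_n$. The second consists of the twisted irreducible characters of the groups $G^\sigma$. These are the common eigenvectors for convolution with $\Fun_{r,0}$. The first basis of $\Fun_{1,n}=\Fun$ is the $n$-th \emph{Shintani basis} $\Sh_n$.

\subsection{Crossed S-matrices}\label{s:S}
We call a spherical fusion category \emph{positive} if its simple objects have positive dimensions. A fusion category of integer Frobenius--Perron dimension has a unique positive spherical structure \cite[Props. 8.23, 8.24]{ENO1}.

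Let $\M$ be a modular category of this kind and $F$ a braided autoequivalence. By \cite{ENO2}, $F$ corresponds to an invertible module category $\M_F$. We give it the positive module trace with $\sum_R(\dim R)^2=\dim\M$. For $C\in\cO_\M^F$ choose $\psi_C:FC\cong C$, normalized as in \cite[\S2.1]{D3}. For $R\in\cO_{\M_F}$ let $\tS_{C,R}$ be the trace of
\[C\otimes R\longrightarrow R\otimes C\longrightarrow FC\otimes R\xrightarrow{\ \psi_C\ }C\otimes R.\]
By \cite[\S2.5]{D3}, the matrix $\tS/\sqrt{\dim\M}$ is unitary, and the complex conjugate of the row of $C$ is proportional to the row of $C^*$. Inverting the braidings also replaces $C$ by $C^*$, so this choice of convention will not matter.

\subsection{Heisenberg triples and induction-restriction functors}\label{s:triples}
A \emph{triple} $(G,N,\cL)$ consists of an affine algebraic group $G$, a connected normal unipotent subgroup $N$ and a $G$-invariant multiplicative local system $\cL$ on $N$. All multiplicative local systems have finite order, so $\cL$ is a point of the Serre dual $N^*$. A complex is \emph{$\cL$-equivariant} if it transforms by $\cL$ under translation by $N$.

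Let $U$ be the unipotent radical of $G^\circ$ and $V=U/N$. If $Z/N$ is a connected central subgroup of $V$, the pullback of $\cL$ by the commutator defines a homomorphism $V\to(Z/N)^*$. If this vanishes on $Z/N$, then $\cL$ extends to $Z$ (\cite[\S7 and Appendix]{Bo}).

\begin{defn}
The triple is \emph{Heisenberg} if $V$ is commutative and $V\to V^*$ is an isogeny. A \emph{polarization} of a Heisenberg triple is a connected subgroup $H\supset N$ with a multiplicative local system $\cK$ extending $\cL$, such that $B=HU$ is a Borel subgroup of $G^\circ$ and $L=H\cap U$ is connected with $2\dim L/N=\dim V$.
\end{defn}

For a polarization, $U/L\to(L/N)^*$ is an isogeny. If $G^\circ$ is reductive, then $(G,1,1)$ is Heisenberg, and a polarization is a Borel subgroup with a Kummer local system.

Fix a Heisenberg triple and a finite nonempty set $I$ of polarizations, both stable under $F$. Let $\Hk_n$ be the sum over $i,j\in I$ of the twisted equivariant derived categories $\D((H_i,\cK_i)\backslash G_n/(H_j,\cK_j))$. We usually omit the indices $i,j$ and sums over them. The \emph{Hecke category} $\Hk=\bigoplus\Hk_n$ is monoidal under
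\[(M*M')(s)=\int_{y\in\widetilde G/H}M(y)\otimes M'(y^{-1}s).\]
Its unit is $\un=\bigoplus\cK_i$. The translate of $\un$ by $\tau$ is an invertible object, also denoted by $\tau$. We call $M$ perverse if $M[\dim H]$ is perverse on $G_n$. Put $\sh1=[1](1/2)$. The restriction and induction functors between $\D_n$ and $\Hk_n$ are
\[\zeta(K)=K*\cK,\qquad \chi(M)(s)=\int_{y\in G/H}M(y^{-1}sy)\sh{\dim G}.\]
Only the components $i=j$ enter these formulas.

\subsection{Main results}
\begin{thm}\label{t:main}
Let $G$ be an affine algebraic group over $\overline{\mathbb F}_p$. One can canonically attach to $G$ a set of isomorphism classes of objects of $\D_G(G)$, called character sheaves, a partition of this set into finite families $\ff$, and a modular category $\M_\ff$ for each family. They have the following properties, in which $F$ is any Frobenius map of $G$.

(i) The category $\M_\ff$ is positive, its dimension is an integer, and its simple objects are indexed by $\ff$.

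(ii) There is a bijection $\coprod_{F\ff=\ff}\cO_{\M_{\ff,F}}\to\Irr(G,F)$, denoted by $R\mapsto\ch_R$.

(iii) Each $F$-stable character sheaf $A$ has a Weil structure $\varphi_A$, canonical up to a scalar. For each $F$-stable family there are a bijection $\ff^F\to\cO_{\M_\ff}^F$, $A\mapsto C_A$, and a choice of these scalars such that
\begin{equation}\label{e:main}
t_{A,\varphi_A}=\frac1{\sqrt{\dim\M_\ff}}\sum_{R\in\cO_{\M_{\ff,F}}}\tS_{C_A,R}\,\ch_R.
\end{equation}
(iv) For sufficiently divisible $n$, the functions (\ref{e:main}) form the basis $\Sh_n$, up to scalars.
\end{thm}

The proof is completed in \S\ref{s:end}. For connected reductive $G$ our character sheaves are those of \cite{L2}.

\begin{rk}
We do not prove that the bijection in (iii) is the restriction of the indexing in (i). We also do not compute the scalars in (iii).
\end{rk}

In \S\ref{s:asym} we attach to $\Hk$ finitely many indecomposable multifusion categories $\J_c$, indexed by \emph{cells} $c$. We identify the simple constituents of the complexes $\chi(M)$, $M\in\Hk_1$, with the simple objects of the categories $\Z(\J_c)_F$, where $c$ is $F$-stable and $\Z$ is the Drinfeld center. The next result is the geometric form of the multiplicity formula of \cite{D5}, and an analogue of \cite[Thm. 4.23]{L1}. Let $K_\CC$ denote the complexified Grothendieck ring.

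\begin{thm}\label{t:mult}
In the setting of \S\ref{s:triples}, the algebra $K_\CC(\Hk_0)$ is semisimple. To its $F$-stable irreducible representations $E$ one can attach distinct pairs $(c_E,C_E)$, with $c_E$ an $F$-stable cell and $C_E\in\cO^F_{\Z(\J_{c_E})}$, and extensions $\widetilde E$ to $K_\CC(\Hk)$, such that for $M\in\Hk_1$ and $R\in\cO_{\Z(\J_c)_F}$
\[\sum_i(-1)^i[R:\pH^i\chi(M)]=\sum_{E:\,c_E=c}\frac{\tS_{C_E,R}\cdot\tr([M],\widetilde E)}{\sqrt{\dim\Z(\J_c)}}.\]
\end{thm}

We prove this in \S\ref{s:pol}. Until the end of that section we stay in the setting of \S\ref{s:triples}.

\section{The Hecke category of a Heisenberg triple}
\subsection{Finiteness and cleanness}
\begin{lem}\label{l:finite}
The objects of $\Hk_n$ are supported on a fixed finite set of double cosets. In particular $\Hk_n$ has finitely many simple perverse objects, and they extend local systems with finite monodromy.
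\end{lem}
\begin{proof}
We may take $n=0$. Let $(H,\cK)$ and $(H',\cK')$ be polarizations. By the Bruhat decomposition, $G$ is a finite union of sets $HUwH'$. Put $J=(L\cap{}^wL')^\circ$. If $uw$ lies in the support of an object, then $\cK$ and ${}^{uw}\cK'$ agree on $J$. This confines $u\in U$ to a fiber of the surjection $U\to(J/N)^*$. The fiber has dimension $\dim U+\dim N-\dim J$, which is also the dimension of the normal subgroup $L\cdot{}^wL'$ of $U$. So the fiber is a finite union of cosets of this subgroup.
\end{proof}

\begin{lem}\label{l:clean}
Let $S$ be a variety with commuting left and right actions of $G$. Let $M$ be a complex on $S$ which is equivariant under conjugation by $H$ and transforms by $\cK$ under left translation by $L$. Put $\widetilde M(s,y)=M(y^{-1}sy)$ on $S\times G/H$, and let $\pi':S\times G/H\to S\times G/B$ be the projection. Then $\pi'_!\widetilde M\to\pi'_*\widetilde M$ is an isomorphism. Hence if $\widetilde M$ is perverse, or pure, so is $\pi'_!\widetilde M$.
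\end{lem}
\begin{proof}
The assertion can be checked after a smooth surjective base change. Base change along $G\to G/B$ and a change of the variable $s$ reduce it to the projection $S\times U/L\to S$ and the complex $M(u^{-1}su)$. Now pull back along the action map $L\times S\to S$. We get
\[M(u^{-1}lsu)\cong\cK(l)\otimes\mathcal E(l,u)\otimes M(u^{-1}su),\]
where $\mathcal E$ is the commutator local system on $L/N\times U/L$. So the integral over $u$ is a direct image under the isogeny $U/L\to(L/N)^*$, followed by the Fourier--Deligne transform. The $!$ and $*$ versions of this transform agree \cite{Sa}. The last assertion follows from Artin's theorem, since $\pi'$ is affine, and from the weight estimates.
\end{proof}

Convolution is a special case. If $M\in\Hk_0$ and $M'$ is an $(H,\cK)$-equivariant complex on a left $G$-variety $S'$, take $M'\boxtimes M$ on $S=S'\times G$. Here $G$ acts on the left on $S'$ and on the right on $G$. Since $G/B$ is projective, we conclude that both convolution and $\chi$ agree with their versions without supports.

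We will use the 2-category of kernels over a base stack. Its objects are stacks over the base, possibly twisted by gerbes. Its 1-morphisms are complexes on fiber products, composed by $!$-convolution. As in any 2-category, a 1-morphism has a right adjoint if the functors of postcomposition with it have right adjoints which commute with precomposition.

Let $\mathbf Y$ be the union of the classifying stacks $BH_i$, twisted by the $\cK_i$, and let $\overline{\mathbf Y}$ have the opposite twist. Then $\Hk_0$ is the category of kernels from $\mathbf Y$ to itself over $BG$. Over $BG\times BG$ we have the correspondence $BG\xleftarrow{\pi}BH\xrightarrow{\phi}\mathbf Y\times\overline{\mathbf Y}$. It defines kernels
\[\mathsf x=\pi_!\phi^*\sh{\dim G},\qquad\mathsf z=\phi_!\pi^*\sh{2\dim H-\dim G}.\]
After base change to $G\backslash G_n/G$ they give $\chi$ and a shift of $\zeta$.

\begin{prop}\label{p:adj}
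(i) The category $\Hk$ is rigid. Both duals of $M$ are isomorphic to the complex $M^\vee(s)=\mathbb DM(s^{-1})\sh{-2\dim H}$.\\
(ii) The kernel $\mathsf x$ is right adjoint to $\mathsf z$.
\end{prop}
\begin{proof}
The right adjoint of convolution with $M$ is convolution without supports with $M^\vee$. The right adjoint of $\phi_!\pi^*$ is $\pi_*\phi^!$, and $\phi$ is smooth. By Lemma \ref{l:clean}, in both cases the $*$-direct image agrees with the $!$-direct image, with arbitrary parameters. So these adjoints commute with precomposition.
\end{proof}

\subsection{Pure objects}\label{s:pure}
A mixed complex will mean one which is defined and mixed over some finite field. For mixed $K,K'$, we let $\Hom^k(K,K')$ be the \emph{weight zero part} of the space of geometric morphisms $K\to K'\sh k$, and we call $k$ the \emph{degree}. We need two facts.

\begin{itemize}
\item[(W1)] If $K$ has weights $\le w$ and $K'$ has weights $>w$, then $\Hom^\bullet(K,K')=0$.
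\item[(W2)] For mixed $K$ and any $w$ there is a triangle $K'\to K\to K''$ of mixed complexes, where $K'$ has weights $\le w$ and $K''$ has weights $>w$.
\end{itemize}

The first follows from \cite[5.1.14]{BBD}. For the second we argue as in \cite{Bn}. Every mixed complex is an iterated extension of pure ones. Over a finite field there are no nonzero morphisms from weights $\le w$ to weights $\ge w+2$ \cite[5.1.15]{BBD}. So by the $3\times3$ lemma the existence of such triangles is stable under extensions.

Let $\Pu=\bigoplus\Pu_n$ be the category of pure objects of weight zero in $\Hk$, with the graded morphism spaces $\Hom^\bullet$. Its perverse objects which are geometrically simple will be called simple. By the decomposition theorem, every object of $\Pu$ is a sum of objects $x\sh k$ with $x$ simple. (Take the weight zero component of a geometric decomposition.) For simple $x,y$ we have
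\begin{equation}\label{e:pos}
\Hom^k(x,y)=0\ \text{ for }k<0,\qquad\dim\Hom^0(x,y)=\delta_{x,y}.
\end{equation}
The same holds for pure objects of $\D_n$. By Lemma \ref{l:clean} and Proposition \ref{p:adj}, $\Pu$ is a rigid monoidal category, and $\chi$ preserves purity of weight zero.

Let $\eta\in\Hom^2(\un,\un)$ be the class of the anticanonical line bundle of $G/B$. For simple $x,y$, Lemma \ref{l:clean} expresses $x*y$ and $\chi(x)$ as direct images of pure perverse sheaves under projective maps with fiber $G/B$. The relative hard Lefschetz theorem \cite[5.4.10]{BBD} then gives:

\begin{itemize}
\item[(HL)] The map $x*\eta^k*y$ induces an isomorphism $\pH^{-k}(x*y)\cong\pH^k(x*y)$, and $\chi(\eta^k*x)$ induces an isomorphism $\pH^{-k}\chi(x)\cong\pH^k\chi(x)$.
\end{itemize}

\subsection{Every representation is induced}
The following proof adapts the use of the Springer sheaf in \cite{MV}.

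\begin{prop}\label{p:all}
If $I$ is large enough, every simple $\cL$-equivariant $R\in\D_1$ is a constituent of $\chi(x)$ for some simple $x\in\Pu_1$.
\end{prop}
\begin{proof}
Take a polarization and write $H=H_u\rtimes T$ with $T$ a maximal torus. Let $Q$ be $\cK|_{H_u}$, extended by zero, and let $\nu=\dim G/B$. By Lemma \ref{l:clean} the complex
\[\mathrm{Sp}(g)=\int_{y\in G^\circ/H}Q(y^{-1}gy)[\dim U+2\nu]\]
is pure, hence semisimple. Consider the partial integral, a complex on $G^\circ\times G^\circ/B$. Its restriction to $Ug\times\{b\}$ vanishes unless the image $\bar g\in G^\circ/U$ is unipotent and $b$ lies in the Springer fiber $\mathcal B_{\bar g}$. In that case it lies in perverse degree $-2\nu$, by Lemma \ref{l:clean} for $U$. Hence $\mathrm{Sp}|_{Ug}$ lies in perverse degrees $\le2\dim\mathcal B_{\bar g}-2\nu$. As the Springer resolution is semismall, $\mathrm{Sp}$ lies in perverse degrees $\le0$.

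The stalk of $\mathrm{Sp}$ at $1$ is nonzero in degree $2\dim G/H-\dim U-2\nu=-\dim N$, and $\mathrm{Sp}$ is $\cL$-equivariant. So $\cL[\dim N]$ is a direct summand of $\mathrm{Sp}$, and $R*\mathrm{Sp}\ne0$. But $R*\mathrm{Sp}$ is an integral of conjugates of $R*Q$. Thus $R*Q\neq0$.

Next, if $P\neq0$ is a complex on a torus, defined over a finite field, then $\int P\otimes\kappa\ne0$ for some Kummer system $\kappa$ of finite order. By induction on the dimension it suffices to treat $\mathbb G_m$. If all perverse constituents of $P$ are Kummer systems, take for $\kappa^{-1}$ a quotient of the top cohomology sheaf. Otherwise choose $\kappa$ so that $\kappa^{-1}$ is not a constituent. Then $H_c(-\otimes\kappa)$ is concentrated in degree zero on each constituent. It is nonzero on those which are not Kummer, since they have positive Euler characteristic \cite[\S8.5]{Ka}.

Apply this to $R*Q$ on a coset of $T$. We get $R*(\cK\otimes\kappa)\ne0$ for some $\kappa$. So $\zeta(R)\ne0$ once $I$ contains $(H,\cK\otimes\kappa)$. We conclude by adjunction and the semisimplicity of $\D_1$.
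\end{proof}

\section{Tube categories}
\subsection{Two ways of cutting a torus}\label{s:tube}
We recall a form of Ocneanu's tube construction. Let $\A=\bigoplus\A_n$ be a rigid monoidal category graded by levels. Its morphism spaces may be graded by degrees, in which case we use the Koszul sign rule.

A \emph{tube morphism} $M\to M'$ of level $r$ is a linear combination of morphisms $f:X*M\to M'*X$ with $X\in\A_r$. These are taken modulo the relations
\begin{equation}\label{e:dinat}
g\circ(\alpha*1)=\pm(1*\alpha)\circ g\qquad(\alpha:X\to X',\quad g:X'*M\to M'*X).
\end{equation}
The composition is $g\cdot f=(g*1)\circ(1*f)$. Let $\T(\A_n)$ be the Karoubi envelope of the category with the objects of $\A_n$ and the tube morphisms of level zero.

The identity of $M'*M*M'$ is a tube morphism $w:M*M'\to M'*M$, which is invertible by rigidity. In particular $u=\id_{M*M}$ is an invertible tube endomorphism of $M\in\A_n$, of level $n$. By (\ref{e:dinat}) it commutes with all tube morphisms.

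We can also read $f:X*M\to M*X'$ as a morphism $X\to X'$, with composition $f\bullet f'=(1*f')\circ(f*1)$. This gives the \emph{mirror} tube category, that of the reversed product. Replacing $M$ by its dual identifies it with the tube category. The identification is the identity on $\A$ and changes the sign of the level of a morphism.

Let $\Sk_{r,n}(\A)$ be the degree zero part of the space of level $r$ tube endomorphisms of objects of $\A_n$, modulo commutators with tube morphisms of level zero. It is spanned by the classes of morphisms $f:X*M\to M*X$ with $X\in\A_r$ and $M\in\A_n$.

\begin{lem}\label{l:cut}
The same construction in the mirror category imposes the same relations on these classes.
\end{lem}
\begin{proof}
By symmetry it suffices to derive the mirror relations. The mirror form of (\ref{e:dinat}) is a commutator with a morphism of $\A$. Next let $f:X*M\to M*X'$ and $f':X'*M'\to M'*X$, with $M'\in\A_0$. Relation (\ref{e:dinat}) for $g=1_{M'}*f*1_{M'}$ and $\alpha=f'$ gives $w\cdot(f\bullet f')=\pm(f'\bullet f)\cdot w$. Since $w$ is invertible, $[f\bullet f']=\pm[f'\bullet f]$.
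\end{proof}

In our examples $\T(\A_n)$ is generated by simple objects satisfying (\ref{e:pos}). Moreover it has an autoequivalence $F$ such that the tube morphisms $M\to M'$ of level $r$ are the morphisms $F^rM\to M'$. Then $\Sk_{r,n}$ is the direct sum of the lines $\Hom^0(F^rA,A)$, where $A$ runs over the $F^r$-stable simple objects of $\T(\A_n)$. We call these the \emph{$M$-lines}, and for $r=0$ we write $[A]$ for the class of $\id_A$. By Lemma \ref{l:cut} there is a second decomposition into \emph{$X$-lines}, indexed by the $F^n$-stable simple objects of $\T(\A_r)$.

\subsection{The case of fusion categories}\label{s:fusion}
Let $\C=\bigoplus_{n\in\ZZ}\C_n$ be the pullback of a positive fusion category faithfully graded by $\ZZ/m_0\ZZ$. The unit object placed in level $m_0$ is an invertible central object. Let $z$ denote its half-braiding. Then $f\mapsto z\cdot f$ and $f\mapsto z\bullet f$ are isomorphisms of $\Sk_{r,n}(\C)$ onto $\Sk_{r+m_0,n}(\C)$ and $\Sk_{r,n+m_0}(\C)$. They preserve both kinds of lines.

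The induction of $m\in\C_n$ to the center $\Z_{\C_0}(\C_n)$ has underlying object $\bigoplus_{x\in\cO_{\C_0}}x\otimes m\otimes x^*$. So induction extends to an equivalence $\T(\C_n)\cong\Z_{\C_0}(\C_n)$ (cf. \cite{Mu}). For $R$ in the center, a tube morphism acts on $\Hom_\C(R,m)$ by the half-braiding of $R$ and a partial trace. Recall that $\Z_{\C_0}(\C_1)=\Z(\C_0)_F$ (see \cite[\S2.2]{D5}).

\begin{lem}\label{l:S}
The $X$-lines of $\Sk_{0,1}(\C)$ are spanned by the vectors $\sum_R\tS_{C,R}[R]$, where $C\in\cO^F_{\Z(\C_0)}$.
\end{lem}
\begin{proof}
The mirror endomorphism algebra of the unit object is $K_\CC(\C)$. Put $e_n=(\dim\C_0)^{-1}\sum_{m\in\cO_{\C_n}}\dim(m)\,m$. Then $e_0$ is the idempotent which cuts out the unit of $\Z(\C_0)$, and $e_1=e_0e_1e_0$. So $e_1$ spans the $X$-line of this unit. Read in the other direction, $m$ is the identity of an object of $\T(\C_1)$, whose class is $\sum_R\dim\Hom_\C(R,m)[R]$. Hence $[e_1]=(\dim\C_0)^{-1}\sum_R\dim(R)[R]$.

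The pair $(C,\psi_C)$ is a central object of $\C$. Consider composition with its half-braiding. In the mirror category this is tensoring with $C$, so it takes the $X$-line of the unit to that of $C$. On $[R]$ it acts by the partial trace of the double braiding, that is, by $\tS_{C,R}/\dim R$.
\end{proof}

\subsection{The induction functor as a trace}
For $X\in\Hk_r$ we have, up to the normalizing shift,
\[\chi(X*M)(s)=\int_{y\in G/H,\ y'\in G_r/H}X(y^{-1}y')\otimes M(y'^{-1}sy).\]
Using $(y',sy)$ as variables gives an isomorphism $\gamma:F^r\chi(M*X)\cong\chi(X*M)$, multiplicative in $X$. For $M=\un$ it is the twist. Given $f:X*M\to M'*X$, define $\chi(f)$ as the composite
\[F^r\chi(M)\to F^r\chi(M*X^\vee*X)\xrightarrow{\gamma}\chi(X*M*X^\vee)\xrightarrow{f}\chi(M'*X*X^\vee)\to\chi(M').\]
This extends $\chi$ to tube morphisms, and $\chi(u)=\vartheta$. For $M'=M\in\Hk_n$ we put $\bt(f)=t_{\chi(M),\chi(f)}$. We obtain linear maps $\bt:\Sk_{r,n}(\Pu)\to\Fun_{r,n}$.

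Let $K\in\D_m$ and $\varphi:F^rK\to K$, with $r>0$. Convolution with $\zeta(K)$ in $\Hk$ is convolution with $K$ on $\widetilde G$. So the equivariance of $K$ and the map $\varphi$ give a morphism $\beta_K:X*\zeta(K)\to\zeta(K)*X$. Conjugating the variable of $K$ by $y$ gives $\chi(\zeta(K)*M)\cong K*\chi(M)$. After this substitution neither $\gamma$ nor $\beta_K$ moves the variable of $K$, so $\chi(\beta_K\bullet f)=\varphi*\chi(f)$. By (\ref{e:GL}),
\begin{equation}\label{e:wilson}
\bt(\beta_K\bullet f)=t_{K,\varphi}*\bt(f).
\end{equation}

\begin{prop}\label{p:ff}
For $M,M'\in\Pu_n$, the functor $\chi$ identifies the tube morphisms $M\to M'$ of level $r$ with $\Hom^\bullet(F^r\chi(M),\chi(M'))$.
\end{prop}
\begin{proof}
Using the invertible object $\tau$, we may assume $r=0$. Let $\mathsf R=\mathsf z\circ\mathsf x$. This is a kernel from $\mathbf Y\times\overline{\mathbf Y}$ to itself, of weights $\le0$. By Lemma \ref{l:finite}, the pure kernels $P$ of weight zero are the sums of products $X\boxtimes X'$ with $X,X'\in\Pu_0$. Such a product acts by $M\mapsto X*M*X'$. We claim that composition gives an isomorphism from the coend over these $P$,
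\begin{equation}\label{e:coend}
\int^P\Hom^\bullet(\mathsf R,P)\otimes\Hom^\bullet(P(M),M')\longrightarrow\Hom^\bullet(\mathsf R(M),M').
\end{equation}
By (W2) there are triangles $\mathsf R\to P^0\to\mathsf R'$ and $\mathsf R'\to P^1\to\mathsf R''$, with $P^0,P^1$ pure of weight zero and $\mathsf R',\mathsf R''$ of weights $\le0$. Let $h$ be either $\Hom^\bullet(-,P)$ or $\Hom^\bullet(-(M),M')$. By (W1), the sequence $h(P^1)\to h(P^0)\to h(\mathsf R)\to0$ is exact. Coends are right exact, and the claim holds for $P^0,P^1$ in place of $\mathsf R$ by Yoneda's lemma. This proves the claim.

By Proposition \ref{p:adj}(ii), the target of (\ref{e:coend}) is $\Hom^\bullet(\chi(M),\chi(M'))$, and $\Hom^\bullet(\mathsf R,P)=\Hom^\bullet(\mathsf x,\mathsf x\circ P)$. The category of kernels from $\mathbf Y\times\overline{\mathbf Y}$ to $BG$ is $\Hk_0$, with $Q\in\Hk_0$ acting by $M\mapsto\chi(M*Q)$. Here $\mathsf x$ corresponds to $\un$, and $\mathsf x\circ(X\boxtimes X')$ corresponds to $X'*X$ by means of $\gamma$. So the source of (\ref{e:coend}) is
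\[\int^{X,X'}\Hom^\bullet(\un,X'*X)\otimes\Hom^\bullet(X*M*X',M')=\int^X\Hom^\bullet(X*M,M'*X),\]
and the map is $f\mapsto\chi(f)$.
\end{proof}

Let $\Sigma_n$ be the set of simple perverse constituents of the complexes $\chi(M)$, $M\in\Pu_n$. By the proposition, these are the simple objects of $\T(\Pu_n)$, and they satisfy (\ref{e:pos}).

\section{Asymptotic multifusion categories}\label{s:asym}
\subsection{The truncated product}
For a simple $x\in\Pu$, let $a(x)$ be the largest $k$ such that $x$ occurs in $\pH^k(y*y')$ for some simple $y,y'$. Thus $0\le a(x)\le\dim G/B$. By (HL), $a(x)\ge k$ if and only if $\id_x$ factors through $P*\eta^k*Q$ for some $P,Q\in\Pu$. This property passes to summands of products with $x$. So the simple objects with $a(x)\geq k$ span a two-sided ideal, which by rigidity is stable under duals.

Fix $a$, and let $\overline\Pu$ be the quotient of $\Pu$ by the ideal spanned by the $x$ with $a(x)>a$. We say that $x\sh{-k}$ lies in degree $k$. By (\ref{e:pos}), the part of lowest degree of an object is a canonical subobject, and the part of highest degree is a canonical quotient. In $\overline\Pu$, a product of two simple objects lies in degrees $[-a,a]$.

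\begin{lem}\label{l:cells}
Let $x,y,y'$ be simple objects of $\overline\Pu$.\\
(i) If $a(x)=a$, then $\Hom^k(\un,x)=\Hom^k(x,\un)=0$ for $k<a$.\\
(ii) If $y*y'$ is nonzero in degree $\pm a$, then $a(y)=a(y')=a$.
\end{lem}
\begin{proof}
Suppose that $x\sh a$ is a summand of $y*y'$, so that $a(x)=a$. Then $\Hom^k(\un,x)$ embeds in $\Hom^{k-a}(y^\vee,y')$. With duality this gives (i). There is also a nonzero morphism $x*y'^\vee\sh a\to y$ of degree zero, whose source lies in degrees $\le0$. So $y$ occurs in $x*y'^\vee$, and $a(y)=a$. The same argument applies to $y'$.
\end{proof}

Let $\J=\bigoplus\J_n\subset\overline\Pu$ consist of the sums of objects $x\sh{-a}$ with $a(x)=a$, and the morphisms of degree zero. It is semisimple. For $x,y\in\J$, the product $x*y$ lies in degrees $[a,3a]$. Let $\iota:x\otimes y\to x*y$ be its part of degree $a$. Both bracketings of a triple product are the part of degree $a$ of the triple convolution, so $\otimes$ is associative.

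By (HL) there is a unique $p:x*y\to x\otimes y$ of degree $-2a$ such that $\mu:=p\circ(x*\eta^a*y)$ satisfies $\mu\iota=\id$. It identifies $x\otimes y$ with the part of degree $3a$.

\begin{lem}\label{l:frob}
We have $(p*1)(1*\iota)=\iota p$ and $(1*p)(\iota*1)=\iota p$. The same identities hold for $\mu$, and $\mu$ is associative.
\end{lem}
\begin{proof}
The map $(p*1)(1*\iota):x*(y\otimes y')\to(x\otimes y)*y'$ has degree $-2a$. So it equals $\iota vp$ for an endomorphism $v$ of $x\otimes y\otimes y'$. Composing with $(x*\eta^a*1)\iota$ gives $\iota=\iota v$, whence $v=\id$. Composing with $x*\eta^a*1$ gives the identity for $\mu$. The other two identities are symmetric to these.

The maps $p(p*1)$ and $p(1*p)$ are both projections onto the part of degree $5a$, so they differ by an automorphism. Then $\mu(\mu*1)$ and $\mu(1*\mu)$ differ by the same automorphism. Both are left inverse to $(\iota*1)\iota$, so it is the identity.
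\end{proof}

\begin{prop}
The category $(\J,\otimes)$ is rigid monoidal. In particular $\J_0$ is a multifusion category.
\end{prop}
\begin{proof}
Let $\varepsilon:d\to\un$, with $d\in\J_0$, represent the functor $\Hom^0(-,\un)$ on $\J$. By Lemma \ref{l:cells}(i), $\Hom^0(P,d)=\Hom^0(P,\un)$ for every sum $P$ of shifts of objects of $\J$ which lies in degrees $\le a$. So for $x,y\in\J$,
\[\Hom^0(y,x\otimes d)=\Hom^0(y,x*d)=\Hom^0(x^\vee*y,d)=\Hom^0(x^\vee*y,\un)=\Hom^0(y,x).\]
The same holds on the other side, so $d$ is a unit.

Put $x^*=x^\vee\sh{-2a}$. Using $p$ we get $\Hom^0(x^*\otimes y,d)=\Hom^0(x^\vee*y,\un)=\Hom^0(y,x)$. Taking $x=d^*$ shows that $d^*\cong d$. Let $\upsilon:\un\to d^*$ be the dual of $\varepsilon$, of degree $2a$.

Now let $x$ be simple. Its evaluation and coevaluation in $\overline\Pu$ factor as $\varepsilon\circ\mathrm{ev}\circ p$ and $\iota\circ\mathrm{coev}\circ\upsilon$, with $\mathrm{ev}:x^*\otimes x\to d$ and $\mathrm{coev}:d^*\to x\otimes x^*$. By Lemma \ref{l:frob}, the zigzag identity in $\overline\Pu$ reads
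\[\id_x=(1*\varepsilon)\,\iota\,(1\otimes\mathrm{ev})(\mathrm{coev}\otimes1)\,p\,(\upsilon*1).\]
So the first zigzag in $\J$ is nonzero, and likewise the second. Rescale $\mathrm{coev}$ to make the first one the identity. The second is then a nonzero idempotent on the simple object $x^*$, hence the identity. Duals on the other side are obtained in the same way.
\end{proof}

The indecomposable summands $\J_c$ of the categories $\J_0$, for all $a$, are the \emph{cells}. They are permuted by $F$, and $\J_n=\J_0*\tau^n$.

\subsection{Truncated induction}
For $A\in\Sigma_n$, let $a(A)$ be the largest $a(x)$ such that $A$ occurs in $\chi(x)$. If $f$ factors through an object of an ideal, then $\chi(f)$ factors through the induction of an object of that ideal. So $\T(\overline\Pu_n)$ is the quotient of $\T(\Pu_n)$ by the $A$ with $a(A)>a$. Write $\overline\chi(M)$ for the image of $M$ in it.

For $f:x\otimes m\to m'\otimes x$ in $\J$, put $j(f)=\iota f\mu$. Lemma \ref{l:frob} gives
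\[(j(g)*1)(1*j(f))=(1*\iota)\,j(g\cdot f)\,(\mu*1).\]
By (\ref{e:dinat}) and $\mu\iota=\id$, it follows that $j(g)\cdot j(f)=j(g\cdot f)$.

\begin{prop}\label{p:j}
The map $j$ induces an equivalence of $\T(\J_n)$ with the semisimple category spanned by the $A\in\Sigma_n$ with $a(A)=a$. The same formula for $j$ gives such an equivalence for the mirror categories.
\end{prop}
\begin{proof}
Let $m,m'\in\J_n$. Tube morphisms $m\to m'$ in $\overline\Pu$ are spanned by the spaces $\Hom^\bullet(x*m,m'*x)$ with $x$ simple, so they have degrees $\ge-2a$. In degree $-2a$ there are no relations (\ref{e:dinat}) with $\alpha$ of positive degree. By Lemma \ref{l:cells}(ii), only the $x$ with $a(x)=a$ contribute there. So $f\mapsto\iota fp$ is a bijection from $\Hom_{\T(\J_n)}(m,m')$ onto $\Hom^{-2a}(\overline\chi(m),\overline\chi(m'))$.

By (HL), a constituent of $\overline\chi(m)$ in degree $a+k$ also occurs in degree $a-k$. It therefore gives an endomorphism of degree $-2k$. So $\overline\chi(m)$ lies in degrees $[0,2a]$. Let $\underline\chi(m)$ be its part of degree $0$. Since $j(f)=(\iota fp)\cdot(\eta^a*m)$, (HL) shows that $j$ induces a bijection
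\[\Hom_{\T(\J_n)}(m,m')\longrightarrow\Hom^0(\underline\chi(m),\underline\chi(m')).\]
It respects composition, and $j(\id_m)$ is a projector onto $\underline\chi(m)$.

Finally let $a(A)=a$, so that $A$ occurs in some $\overline\chi(m)$. The identity $\mu\iota$ of $m$ factors through $m*\eta^a*d$. Applying $\gamma$, we see that $\chi(\eta^a*d*m)$ is nonzero on the $A$-isotypic part of the perverse cohomology of $\overline\chi(d*m)$. Now $d*m$ is a sum of shifts of objects $m'\in\J_n$. So $\eta^a$ is nonzero on the $A$-isotypic part of some $\overline\chi(m')$, and then $A$ occurs in $\underline\chi(m')$.

Lemma \ref{l:frob} is symmetric, and $\chi(\eta*m)=\chi(m*\eta)$. So the same proof applies to the mirror categories.
\end{proof}

Each line of $\Sk_{r,n}(\Pu)$ has an $a$-value. Let $\Sk^{>a}$ be the kernel of $\Sk_{r,n}(\Pu)\to\Sk_{r,n}(\overline\Pu)$. It is the sum of the $M$-lines of value $>a$, and also the sum of the $X$-lines of value $>a$. By Proposition \ref{p:j}, $j$ induces an isomorphism
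\begin{equation}\label{e:gr}
\Sk_{r,n}(\J)\cong\Sk^{>a-1}/\Sk^{>a}
\end{equation}
which respects both kinds of lines.

\subsection{Integrality}\label{s:int}
\begin{lem}\label{l:deg}
Suppose that $F$ defines an $\mathbb F_q$-structure for which $G^\circ/U$ is split. There is a finite set of polynomials $D\in\mathbb Q[x]$ such that, for large $m$, every irreducible character of $G^{F^m}$ lying over the trace function of $\cL^{\pm1}$ has degree $p^kD(q^m)$ for some $D$ and some integer $k$.
\end{lem}
\begin{proof}
Let $\rho$ be a constituent of the restriction to $U^{F^m}$, and put $\overline G=(G^\circ/U)^{F^m}$. Then $\rho$ is determined by a linear character of the preimage of $\ker(V\to V^*)^{F^m}$. The group $G^\circ$ acts trivially on this finite kernel. So $\overline G$ permutes these linear characters through a homomorphism to a $p$-group, which is trivial for large $m$.

The obstruction in $H^2(\overline G,\CC^\times)$ to extending $\rho$ has $p$-power order \cite[6.28 and Ch. 11]{Is}. For large $m$, the split simply connected groups over $\mathbb F_{q^m}$ have trivial Schur multiplier \cite{St}. Hence $H^2(\overline G,\CC^\times)$ has no $p$-torsion, and $\rho$ extends. By Clifford theory our degree is the product of $\rho(1)$, a character degree of $\overline G$ and a divisor of $|G/G^\circ|$. The character degrees of $\overline G$ are values of finitely many rational polynomials \cite{L1}.
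\end{proof}

\begin{prop}\label{p:int}
The component fusion categories of $\J_0$ have integer Frobenius--Perron dimension.
\end{prop}
\begin{proof}
Such a dimension is an algebraic integer, and it is the formal codegree $f$ of an irreducible representation $E$ of $K_\CC(\J_0)$. This means that $f\dim E=\sum_x\tr(x,E)\tr(x^*,E)$. We show that $f$ is rational.

Replace $F$ by a power, so that Lemma \ref{l:deg} applies and all polarizations in $I$ and all simple objects $x\in\Pu_0$ are defined over $\mathbb F_q$. Let $W_m$ be the sum of the representations of $G^{F^m}$ induced from the trace functions of the $\cK_i$. The proof of Lemma \ref{l:finite} applies to functions as well, so $W_m$ has bounded length.

The $F^m$-trace functions $c_x$ of the simple objects span a subalgebra $\mathbf H_m$ of $\mathrm{End}_{G^{F^m}}(W_m)$. It has the trace
\[\tr_0(h)=\sum_ih_{ii}(1)=\frac{|H^{F^m}|}{|G^{F^m}|}\tr(h,W_m).\]
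Let $m\to\infty$ in such a way that $(\lambda/|\lambda|)^m\to1$ for the finitely many Frobenius eigenvalues $\lambda$ on the multiplicity spaces of the complexes $x*y$ and $x^\vee$. By the usual weight estimate for simple perverse sheaves, $\tr_0(c_xc_{y^\vee})\to\delta_{x,y}$. So $\mathbf H_m$ is eventually a symmetric algebra with basis $(c_x)$.

Put $b_x=(-q^{m/2})^{-a}c_x$. The $b_x$ with $a(x)=a$ form a basis of an ideal in a quotient of $\mathbf H_m$. Its structure constants converge to those of the semisimple algebra $K_\CC(\J_0)$. So it is eventually semisimple, and it has an irreducible representation $E_m$ with $\tr(b_x,E_m)\to\tr(x,E)$. View $E_m$ as an $\mathbf H_m$-module. Then $\tr(b_x,E_m)$ vanishes if $a(x)>a$. It tends to zero if $a(x)<a$, by Lemma \ref{l:cells}(ii). Hence the Schur element $s_m$ of $E_m$ satisfies $q^{-ma}s_m\to f$.

By \cite[\S7.2]{GP}, there is an idempotent $e_m\in\mathbf H_m$ with $\tr_0(e_m)=1/s_m$. Thus
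\[1/f=\lim q^{ma}\,\dim(e_mW_m)\,|H^{F^m}|/|G^{F^m}|.\]
By Lemma \ref{l:deg}, this expression is a sum of boundedly many positive terms $p^kD(q^m)$, with $D$ in a fixed finite subset of $\mathbb Q(x)$. Along a subsequence each term converges, and its limit is rational.
\end{proof}

So each $\Z(\J_c)$ is a positive modular category of integer dimension. Let $\Sigma_n(c)\subset\Sigma_n$ be the set corresponding to $\J_c*\tau^n$ under Proposition \ref{p:j}. It is empty unless $F^nc=c$.

Choose a simple summand $e$ of the unit of $\J_c$, and put $\C=e\otimes\J\otimes e$. The tube category of $\C$ is a full subcategory of that of $\J$. By means of the isomorphisms $w$, every object of $\J_c*\tau^n$ is a summand there of an object of $\C_n$. So $\Sigma_0(c)\cong\cO_{\Z(\J_c)}$.

Suppose that $c$ is $F$-stable. Then $\C$ is determined by the invertible $\C_0$-bimodule category $\C_1$. Hence it is pulled back from a $\ZZ/m_0\ZZ$-graded fusion category (see \cite[\S2.5]{D5} and \cite{ENO2}). The latter has integer Frobenius--Perron dimension, so \S\ref{s:fusion} applies. We get $\Sigma_1(c)\cong\cO_{\Z(\J_c)_F}$. Moreover, if $r=1$ or $n=1$, then $\Sk_{r,n}(\J)$ is the sum of the spaces $\Sk_{r,n}(\C)$ over the $F$-stable cells of $\J_0$.

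\section{Proof of the main results}
\subsection{Eigenvectors for convolution}
\begin{prop}\label{p:eigen}
Let $r>0$ and $X\in\Pu_r$. Let $\epsilon$ be a primitive idempotent on $X$ in the mirror category. There is a linear form $\omega$ on $\Fun_{r,r}$ such that
\[h*\bt(f)=\omega(h)\,\bt(u\bullet f)\]
for all $h\in\Fun_{r,r}$ and all $f=\epsilon\bullet f\bullet\epsilon$ of degree zero and any level. In particular $\bt(f)$ is zero or a common eigenvector for convolution with $\Fun_{r,0}$.
\end{prop}
\begin{proof}
We may assume $h=t_{K,\vartheta}$ with $K\in\D_r$ simple, as these functions form a basis. By (\ref{e:wilson}), $h*\bt(f)=\bt(\beta_K\bullet f)$. The object $\zeta(K)$ need not be pure, so we replace it by pure objects.

Let $Q\in\Hk_r$ be mixed and $\beta\in\Hom^0(X*Q,Q*X)$. Take a triangle $Q'\to Q\to Q''$ as in (W2). Convolution with $X$ preserves both weight bounds, by Lemma \ref{l:clean}. So the composite $X*Q'\to Q''*X$ vanishes by (W1), and $\beta$ extends to a morphism of triangles $(\beta',\beta,\beta'')$. We may replace $\beta',\beta''$ by their components of weight zero.

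The maps $\chi(\beta'\bullet f)$, $\chi(\beta\bullet f)$, $\chi(\beta''\bullet f)$ again form a morphism of triangles. The long exact sequences of stalks give
\[\bt(\beta\bullet f)=\bt(\beta'\bullet f)+\bt(\beta''\bullet f).\]
Repeating this we reach pure objects, which we twist to weight zero. So there is a mirror endomorphism $v$ of $X$ in $\Pu$, independent of $f$, with $\bt(\beta_K\bullet f)=\bt(v\bullet f)$. By Lemma \ref{l:cut} this equals $\bt(\epsilon\bullet v\bullet\epsilon\bullet f)$. Finally $\epsilon\bullet v\bullet\epsilon$ has level $r$ and degree zero, so it is a multiple of $u\bullet\epsilon$.

For the last assertion, let $\delta\in\Fun_{r,r}$ be the characteristic function of $\{s=\sigma\}$. Convolution with $\delta$ is invertible, and $\delta*\Fun_{r,0}*\bt(f)$ has dimension at most one.
\end{proof}

\subsection{Splitting the filtration}
\begin{prop}\label{p:split}
Suppose that $r,n>0$, or that $(r,n)$ is $(1,0)$ or $(0,1)$. Then for each $a$, the $M$-lines of value $a$ and the $X$-lines of value $a$ span the same subspace of $\Sk_{r,n}(\Pu)$.
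\end{prop}
\begin{proof}
Let $r,n>0$. The map $\bt$ sends the $M$-lines to distinct lines of the first basis of \S\ref{s:fun}, so it is injective. By Proposition \ref{p:eigen} it then sends the $X$-lines to distinct lines of the second basis. So both spans are the orthogonal complement of $\Sk^{>a}$ in $\Sk^{>a-1}$.

We deduce the case $(1,0)$ by deforming $n$. Let $\mathbf O$ be the ring of functions $\ZZ\to\CC$ spanned by the functions $n^k\lambda^n$. Every integer is a point of $\operatorname{Spec}\mathbf O$, and the positive integers are dense.

Let $P$ be the sum of the simple objects of $\Pu_0$, and fix an isomorphism $\tau*P\cong P*\tau$. It makes $F$ act on the morphisms between convolution powers $P^k$. It also gives an invertible tube endomorphism $v$ of $P*\tau^n$, of level one.

Let $\Lambda_n$ be the algebra of tube endomorphisms of $P*\tau^n$ of level and degree zero. It is the quotient of $\bigoplus_k\Hom^0(P^k*P,P*P^k)$ by the relations $g\circ(\alpha*1)=\pm(1*F^n\alpha)\circ g$. The formula for the product does not involve $n$, and the matrix coefficients of $F^n$ lie in $\mathbf O$. So this presentation defines an $\mathbf O$-algebra $\Lambda$ with fibers $\Lambda_n$. It has an automorphism $F$, which specializes to conjugation by $v$. As a module it is generated by the summand $k=1$, so it is finite over $\mathbf O$.

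The $X$-lines of $\Sk_{1,n}$ are spanned by the elements $u^n\bullet\epsilon$, with $\epsilon$ primitive. For $f\in\Hom^0(P*P,P*P)$, the coordinates of $[f\cdot v]\in\Sk_{1,n}$ in this basis lie in $\mathbf O$. Indeed, in the mirror category $f\cdot v$ has the form $f_0\bullet v_0^n$, where $f_0,v_0$ are endomorphisms of $P*\tau$ independent of $n$. The coordinates are the supertraces of $f_0\bullet(v_0\bullet u^{-1})^n$ on fixed multiplicity spaces.

An $M$-line of $\Sk_{1,0}$ is spanned by some $[g\cdot v]$, where $g\in e\Lambda_0F(e)$ and $e$ is an idempotent with $e\Lambda_0e=\CC e$. Idempotents lift in finite algebras over henselian rings. So over an \'etale neighborhood $\mathbf O'$ of the point $0$ we can lift $e$ to an idempotent $e'\in\Lambda'=\Lambda\otimes\mathbf O'$, and $g$ to $g'\in e'\Lambda'F(e')$. By Nakayama's lemma we may assume $e'\Lambda'e'=\mathbf O'e'$. Then at every point above an integer $n$, the class $[g'\cdot v]$ lies in an $M$-line of $\Sk_{1,n}$.

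Suppose that $[g\cdot v]$ had nonzero coordinates on two $X$-lines of different values. This is an open condition on $\operatorname{Spec}\mathbf O'$, and \'etale maps are open. So it would hold at a point above some $n>0$, contrary to the first case. Hence our $M$-line lies in the span of the $X$-lines of a single value. By the two descriptions of $\Sk^{>a}$, this is its own value.

The mirror argument deduces the case $(0,1)$ from the cases $(r,1)$.
\end{proof}

In these cases (\ref{e:gr}) lifts to an embedding of $\Sk_{r,n}(\J)$ in $\Sk_{r,n}(\Pu)$ which respects both kinds of lines.

\subsection{The polarized case}\label{s:pol}
\begin{proof}[Proof of Theorem \ref{t:mult}]
By (\ref{e:pos}), the object $\un$ has no mirror endomorphisms of negative degree, and those of degree zero form the algebra $K_\CC(\Hk)$. By Proposition \ref{p:ff} and (HL), $\chi(\un)$ is perverse. So $K_\CC(\Hk_0)$ is semisimple, and its irreducible representations are the multiplicity spaces of $\chi(\un)$.

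Each $F$-stable $E$ thus determines an $X$-line in $\Sk_{0,1}(\Pu)$, and an extension $\widetilde E$ amounts to a generator $b_E$ of this line. By Proposition \ref{p:split} and Lemma \ref{l:S}, we can choose $b_E=\sum_R\tS_{C_E,R}[R]/\sqrt{\dim\Z(\J_{c_E})}$.

By additivity we may assume that $M$ is simple. The class of $\id:\un*M\to M*\un$ is $\sum_E\tr([M],\widetilde E)\,b_E$. Its coordinate on $[R]$ is also $\sum_i(-1)^i[R:\pH^i\chi(M)]$.
\end{proof}

\begin{lem}\label{l:kron}
Let $b\in\Fun$, and let $\Delta$ be an invertible operator which is diagonal in the basis $\Irr(G,F)$. Suppose that $\Delta^kb$ is proportional to an element of $\Sh_{km_0}$ for every $k\ge1$. Then $b$ is proportional to an element of $\Sh_n$ for all sufficiently divisible $n$.
\end{lem}
\begin{proof}
Normalize twisted characters by using extensions with finite image. They then have norm one and algebraic integer values, and their Galois conjugates are of the same kind. So their coordinates in $\Irr(G,F)$ have a fixed denominator and bounded conjugates, hence bounded Weil height. Let $\lambda,\lambda'$ be the eigenvalues of $\Delta$ at two characters occurring in $b$. The heights of $(\lambda/\lambda')^k$ are bounded, so $\lambda/\lambda'$ is a root of unity by Kronecker's theorem.
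\end{proof}

\begin{prop}\label{p:pol}
Let $c$ be an $F$-stable cell. The trace functions $t_A$ of the $A\in\Sigma_0(c)^F$ agree, up to order and nonzero scalars, with the functions $\sum_{R\in\Sigma_1(c)}\tS_{C,R}\ch_R$ for $C\in\cO^F_{\Z(\J_c)}$. For sufficiently divisible $n$ they also agree in this sense with the trace functions of the objects in $\Sigma_n(c)^F$.
\end{prop}
\begin{proof}
Let $\C$ be as in \S\ref{s:int}, and let $z$ be as in \S\ref{s:fusion}.

\emph{Step 1.} Take $r=1$ and $h=\delta$ in Proposition \ref{p:eigen}. We get $\bt(u^n\bullet\epsilon)=\omega(\delta)\,\bt(u^{n+1}\bullet\epsilon)$ in $\Fun$, for all $n$. Since $\bt$ is injective on $\Sk_{1,1}$, we have $\omega(\delta)\ne0$. So the $\bt(\epsilon)$, for nonisomorphic $\epsilon$, are nonzero multiples of distinct irreducible characters. Moreover the space $W=\bt(\Sk_{1,n}(\C))$ does not depend on $n\ge0$, and the $t_A$ form a basis of it.

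Since $j$ is multiplicative, it takes $z^k\bullet\epsilon$ to $\lambda_\epsilon^k\,u^{km_0}\bullet j(\epsilon)$ for some scalar $\lambda_\epsilon\neq0$. So there is an invertible diagonal operator $\Delta$ with $\bt(z^k\bullet b)=\Delta^k\bt(b)$ for all $b\in\Sk_{1,0}(\C)$. If $b$ spans an $M$-line, so does $z^k\bullet b$. By Lemma \ref{l:kron}, for sufficiently divisible $n$ the $t_A$ are proportional to the elements of $\Sh_n$ lying in $W$. These are the trace functions of $\Sigma_n(c)^F$.

\emph{Step 2.} Define an invertible operator $\Theta$ on $\Fun$ by $\Theta h(\sigma,g)=h(g\sigma,g)$. The twist of a simple object $A$ is a scalar, so each $t_A$ is an eigenvector of $\Theta$. Hence $\Theta W=W$. On the other hand, $W=\bt(\Sk_{1,1}(\C))$ is spanned by the functions $t_{R,\vartheta}=\pm\Theta\ch_R$ for $R\in\Sigma_1(c)$. So $W$ is spanned by these $\ch_R$.

\emph{Step 3.} We now exchange the two levels. Put $n=km_0$. By Lemma \ref{l:S} and the multiplicativity of $j$, the $X$-lines of $\Sk_{n,1}(\C)$ are spanned by the vectors
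\[\sum_R\tS_{C,R}\,\lambda_R^k\,u^n\cdot[R],\]
for some nonzero scalars $\lambda_R$. Since $\chi(u)=\vartheta$, the value of $\bt(u^n\cdot[R])$ at $(gs^n,s)$ is $(-1)^{\dim G}\tr(g,R_s)$. By Proposition \ref{p:eigen}, $\bt$ maps each $X$-line to the line of a twisted irreducible character of a group $G^\sigma$, $\sigma\in G_n$. This says that $\sum_R\tS_{C,R}\lambda_R^k\,\overline{\ch_R}$ is proportional to an element of $\Sh_n$.

Apply Lemma \ref{l:kron} and then complex conjugation. The latter preserves, up to scalars, both $\Sh_n$ and the set of rows of $\tS$. So for sufficiently divisible $n$ the functions $\sum_R\tS_{C,R}\ch_R$ are proportional to elements of $\Sh_n$. By Step 2 they form a basis of $W$. Comparing with Step 1 completes the proof.
\end{proof}

\subsection{General Heisenberg triples}
We prove Theorem \ref{t:main} for all triples $(G,N,\cL)$; the theorem itself is the case $N=1$. For a triple, character sheaves are $\cL$-equivariant, and (ii) concerns the $\ch_R$ with $R$ $\cL$-equivariant. Part (iv) says that the functions (\ref{e:main}) are trace functions of simple $\cL$-equivariant objects of $\D_n$.

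A Heisenberg triple may have no polarization, for instance when $\dim V$ is odd. We therefore pass to the Heisenberg triple $(G\times U,\,N\times N,\,\cL\boxtimes\cL^{-1})$.

\begin{lem}
The latter triple has a polarization.
\end{lem}
\begin{proof}
Choose a generic cocharacter of a maximal torus $T\subset G^\circ$. Its centralizer in $G^\circ$ is $T\times U^T$. Denote its attracting and repelling subgroups by superscripts $\pm$. Put
\[P=(G^+\times U^+)\rtimes(T\times U^T),\qquad H=(N\times N)P,\]
where $T$ lies in the first factor and $U^T$ is embedded diagonally.

The restriction of $\cL$ to $N^+$ is invariant under a contracting action of $\mathbb G_m$, hence trivial. So $\cL\boxtimes\cL^{-1}$ is trivial on the connected group $P\cap(N\times N)=(N^+\times N^+)\rtimes N^T$. Its pullback to $(N\times N)\rtimes P$ is multiplicative, and therefore descends to a multiplicative local system on $H$.

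The group $H(U\times U)$ is a Borel subgroup, and $L=H\cap(U\times U)$ is connected. The image of $L$ in $V\times V$ is isotropic of dimension $2\dim V^++\dim V^T$. Hence $\dim V^+\le\dim V^-$. Inverting the cocharacter gives equality, so the image has dimension $\dim V$.
\end{proof}

Consider the cells $c$ of this triple, for all finite sets $I$. Enlarging $I$ does not change $a(x)$, because $x=x\otimes e$ for a summand $e$ of $d$ which involves no new polarization. So the old $\J_c$ is a corner of a new one. The center of $\J_c$ and, by Proposition \ref{p:j}, the sets $\Sigma_n(c)$ do not change. The cells and the sets $\Sigma_0(c)$ do not depend on $F$, since any two Frobenius maps have a common power.

Let $\Gamma=\ker(V\to V^*)$. By \cite{D1}, the $\cL^{-1}$-equivariant objects of $\D_U(U)$ are sums of shifts of translates $e_\alpha$, $\alpha\in\Gamma$, of $\cL^{-1}[2\dim N]$. The $e_\alpha$ span a pointed nondegenerate braided fusion category $\M'$. In particular every object of $\Sigma_0(c)$ is, up to shift, of the form $A\boxtimes e_\alpha$ with $A\in\D_G(G)$ simple perverse. We define the family $\ff$ to be the set of these $A$.

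Convolution with $e_\alpha$ acts on $\Hk$ by a translation. Through the braiding it is a bimodule autoequivalence of $\Pu_0$, and hence of $\J_c$. This gives a braided functor $\M'\to\Z(\J_c)$, which is an embedding by \cite[Cor. 3.26]{DMNO}. By \cite[Thm. 3.13]{DGNO},
\[\Z(\J_c)=\M_\ff\boxtimes\M',\]
where we define $\M_\ff$ to be the centralizer of $\M'$.

Both $j$ and $\chi$ commute with the action of $e_\alpha$. So tensoring with $e_\alpha$ corresponds to convolution with $e_\alpha$ on $\Sigma_n(c)$. Hence $\Sigma_0(c)=\ff\times\Gamma$, and passing to $\Gamma$-orbits gives $\cO_{\M_\ff}\cong\ff$. With Proposition \ref{p:int} this proves (i).

Let $c$ be $F$-stable. Then $\Z(\J_c)_F=\M_{\ff,F}\boxtimes\M'_F$, and the crossed S-matrix is a tensor product. The $\Gamma$-orbits on $\Sigma_1(c)$ are indexed by $\cO_{\M_{\ff,F}}$, and each has $|\Gamma^F|$ elements. Now $\Gamma^F$ is the radical of the commutator form on $V^F$. So $|\Gamma^F|$ is also the number of simple $\cL^{-1}$-equivariant objects $R'$ of $\D_U(U\tau)$. Each orbit therefore consists of all $R\boxtimes R'$ with a fixed $R$. With Proposition \ref{p:all} this proves (ii).

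The simple objects of $\M'_F$ all have the same dimension. So Proposition \ref{p:pol} for $C\boxtimes\un$ shows that
\[\Big(\sum_R\tS_{C,R}\ch_R\Big)\otimes\sum_{R'}\ch_{R'}\]
is proportional to $t_A\otimes t_{e_\alpha}$ for some $A\in\ff^F$. The map $C\mapsto A$ is injective. It is bijective because $|\ff^F|\,|\Gamma^F|=|\Sigma_0(c)^F|=|\cO^F_{\M_\ff}|\,|\Gamma^F|$. This proves (iii). Part (iv) follows from Proposition \ref{p:pol}, since the simple objects of level $n>0$ for $G\times U$ are external products.

\subsection{Completion of the proof}\label{s:end}
We argue by induction on $\dim G/N$, following \cite{Bo,BD}. Let $Z/N$ be the identity component of the center of $V$. Let $N'/N$ be the identity component of the kernel of $Z/N\to(Z/N)^*$. If $V$ is not commutative, the last nontrivial term of its lower central series lies in $N'/N$. So if $N'=N$, the triple is Heisenberg and we are done.

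Otherwise, the extensions of $\cL$ to $N'$ form a torsor $\mathcal X$ under $(N'/N)^*$, on which $G$ acts. For $\cL'\in\mathcal X$ with stabilizer $G'$, the theorem holds for $(G',N',\cL')$. For an $\cL'$-equivariant $K\in\D_{G'}(G')$, extended by zero, put
\[\ind(K)(s)=\int_{y\in G/G'}K(y^{-1}sy).\]
We define the character sheaves of $(G,N,\cL)$ to be the complexes $\ind(A)$. Here $\cL'$ runs over $\mathcal X/G$ and $A$ over the character sheaves of $(G',N',\cL')$. The families, modular categories and Weil structures are inherited.

If $\cL''\in\mathcal X$, convolution with $\cL''[2\dim N']$ kills the integrand unless ${}^y\cL'=\cL''$. So it sends $\ind(A)$ to $A$ if $\cL''=\cL'$, and to zero if $\cL''$ is not conjugate to $\cL'$. Thus $\ind(A)$ determines $(\cL',A)$ up to conjugacy. This gives (i), and shows that only the $F$-stable orbits contribute $F$-stable families. For such an orbit, the stabilizer of $\cL'$ in $\widetilde G$ is the extended group of a Frobenius map of $G'$.

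The same formula defines $\ind$ at level $n$ whenever the orbit is $F^n$-stable. Let $n>0$ and $s\in G_n$. A simple object supported on the orbit of $s$ is $\cL$-equivariant exactly when $N^s$ acts on its stalk by the character attached to $\cL$ by the Lang covering. By Lang's theorem, $\mathcal X^s$ is a torsor under the character group of $N'^s/N^s$. So it parametrizes the irreducible characters of $N'^s$ lying over the given character of $N^s$. The stalk of $\ind(K)$ at $s$ is $\bigoplus_{y\in(G/G')^s}K_{y^{-1}sy}$.

By Clifford's theorem, $\ind$ is therefore a bijection from the simple $\cL'$-equivariant objects of level $n$, taken over all $F^n$-stable orbits, onto the simple $\cL$-equivariant objects of $\D_n$. For $n=1$ this gives (ii).

Finally, for a function $h$ put
\[\ind h(\sigma,g)=\sum_{y\in(G/G')^\sigma}h(y^{-1}\sigma y,y^{-1}gy).\]
Then $\ind\ch_R=\ch_{\ind R}$. By the trace formula, $\ind t_K=t_{\ind K}$ at every level. Applying $\ind$ to (iii) and (iv) for $(G',N',\cL')$ gives (iii) and (iv) for $(G,N,\cL)$.

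When $N=1$, the functions (\ref{e:main}) form a basis of $\Fun$, by (ii) and the unitarity of the crossed S-matrices. So for sufficiently divisible $n$ they exhaust $\Sh_n$. This completes the proof of Theorem \ref{t:main}.\qed

\end{document}
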